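\documentclass[a4paper,american,cleveref,autoref]{lipics-v2021}
\nolinenumbers
\hideLIPIcs
\usepackage{amsmath,amssymb,mathtools,booktabs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}

\title{Nearly Tight Approximability of Network Design for Potential-Based Flows}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Approximability of Potential-Based Network Design}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Mathematics of computing~Network flows}
\ccsdesc[500]{Mathematics of computing~Approximation algorithms}
\keywords{network design, potential-based flows, effective resistance, hardness of approximation}

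\begin{document}
\maketitle

\begin{abstract}
We study the problem of building a cheapest network that carries a potential-based flow from a source to a sink within a given potential bound. For general graphs with fixed costs and conductance bounds, the problem was known to be $\mathsf{APX}$-hard. We show that its best possible approximation ratio on graphs with $m$ arcs is $2^{(\log m)^{1/2+o(1)}}$, unless $\mathsf{NP}$ has randomized quasi-polynomial algorithms. The upper bound is a randomized polynomial-time algorithm with ratio $2^{O(\sqrt{\log m\log\log m})}$ for arbitrary costs and conductance bounds. It meets the potential bound exactly for electrical networks and up to an exponentially small error for nonlinear flow laws. The lower bound holds even if the potential bound may be violated by a large factor. It also answers a question of Chan, Lau, Schild, Wong, and Zhou.
\end{abstract}

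\section{Introduction}

In electricity, gas, and water networks, the routes taken by the flow are dictated by node potentials such as voltages or pressures. The standard model consists of a directed graph $G=(V,A)$ and a conductance $y_a\geq0$ for each arc. Potentials $\pi\in\R^V$ induce the flow
\[
f_a=y_a\sign(\pi_v-\pi_w)\,\abs{\pi_v-\pi_w}^{1/r}\qquad\text{on each arc }a=(v,w),
\]
where a negative value stands for flow from $w$ to $v$. The exponent $r\geq1$ is a fixed rational number. The case $r=1$ is Ohm's law, and $r=2$ is used for gas pipelines. The potential difference needed to drive one unit of flow from a source $s$ to a sink $t$ is the \emph{effective resistance} $R^y_{s,t}$.

Klimm, Pfetsch, Skutella, and Strubberg~\cite{KPSS} ask for the cheapest conductances that keep this difference below a bound $B>0$. Each arc has a fixed cost $\gamma_a\geq0$, a variable cost $c_a\geq0$, and a conductance bound $\bar y_a\in(0,\infty]$. The \emph{Network Design Problem} is
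\begin{equation}\label{eq:problem}
\inf_y\ \sum_{a\,:\,y_a>0}(\gamma_a+c_ay_a)\qquad\text{s.t.}\qquad R^y_{s,t}\leq B,\quad 0\leq y\leq\bar y.
\end{equation}
As in~\cite{KPSS}, an arc with $c_a=0$ and $\bar y_a=\infty$ may receive infinite conductance at cost $\gamma_a$.

Klimm et al.\ approximate~\eqref{eq:problem} arbitrarily well in three cases: without conductance bounds, without fixed costs, and on series-parallel graphs with positive variable costs. For the general problem they prove $\mathsf{APX}$-hardness and give no algorithm. The general problem is the subject of this paper.

\subsection{Our Results}

We give nearly matching upper and lower bounds in terms of $m=\abs A$. \Cref{tab:results} compares them with those of~\cite{KPSS}.

In \Cref{sec:general} we present a randomized polynomial-time algorithm with approximation ratio $2^{O(\sqrt{\log m\log\log m})}$. It needs no assumption on the graph, the costs, or the magnitude of the numbers. For $r=1$ its solution is exactly feasible. For $r>1$, where effective resistances can be irrational, it guarantees $R^y_{s,t}\leq(1+\varepsilon)B$ in time polynomial in $\log(1/\varepsilon)$, and the ratio does not depend on $\varepsilon$.

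The main tool, developed in \Cref{sec:library}, concerns ordinary capacitated graphs with fixed costs. We compute polynomially many circulations of small cost and congestion such that every cheap feasible circulation is an economical linear combination of them. The algorithm uses these circulations as descent directions. From time to time it rebuilds the network, so that the cost does not grow with the number of descent steps.

In \Cref{sec:complexity} we show that the exponent $1/2$ is optimal. Every constant ratio is $\mathsf{NP}$-hard, and a ratio of $2^{(\log m)^{1/2-\varepsilon}}$ would put $\mathsf{NP}$ into quasi-polynomial time. If 3-SAT needs time $2^{n^{\Omega(1)}}$, the lower bound becomes $2^{\Omega(\sqrt{\log m/\log\log m})}$. This leaves a gap of a factor $O(\log\log m)$ in the exponent, which we do not close. We also leave open whether the algorithm can be derandomized.

\begin{table}[t]
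\centering
\caption{Approximability of Problem~\eqref{eq:problem} on general graphs with fixed costs and conductance bounds. The new lower bounds hold even if $B$ may be exceeded by the same factor.}
\label{tab:results}
\small
\begin{tabular}{@{}llll@{}}
\toprule
bound & assumption & \cite{KPSS} & this paper\\
\midrule
upper & none & -- & $2^{O(\sqrt{\log m\log\log m})}$ [Thm.~\ref{thm:main}]\\
lower & $\mathsf P\neq\mathsf{NP}$ & $96/95$ & every constant [Thm.~\ref{thm:hard}]\\
lower & $\mathsf{NP}$ not in quasi-polynomial time & -- & $2^{(\log m)^{1/2-\varepsilon}}$ [Thm.~\ref{thm:hard}]\\
lower & 3-SAT needs time $2^{n^{\Omega(1)}}$ & -- & $2^{\Omega(\sqrt{\log m/\log\log m})}$ [Thm.~\ref{thm:hard}]\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Related Work}

Apart from~\cite{KPSS}, the closest work is that of Chan, Lau, Schild, Wong, and Zhou~\cite{Chan}. For $r=1$ they minimize the effective resistance subject to a budget, and they obtain a constant ratio for unit costs and unit conductances. For the weighted problem they rule out a ratio of $2-\varepsilon$ under the small-set expansion conjecture and ask whether a constant ratio is possible. \Cref{cor:chan} shows that it is not, unless $\mathsf P=\mathsf{NP}$. For Problem~\eqref{eq:problem} with $c\equiv0$, buying all arcs up to a cost threshold gives ratio $m$. We know of no earlier sublinear ratio on general graphs.

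The analogous problem for classical flows is single-pair capacitated network design. Even, Kortsarz, and Slany~\cite{EKS} show that it is as hard to approximate as Label Cover on directed graphs, and Chakrabarty, Krishnaswamy, Li, and Narayanan~\cite{CKLN} extend this to undirected graphs. Hajiaghayi, Khandekar, Kortsarz, and Nutov~\cite{HKKN} give algorithms for special cases. Our reduction starts from a label-selection gadget of the kind used in this literature. With potential-based flows the gadget yields only a constant gap, which we amplify by substituting it into itself.

Our algorithm borrows several ideas. The descent follows the iterative refinement of Adil, Kyng, Peng, and Sachdeva~\cite{AKPS}, and our circulations play the role that minimum-ratio cycles play in the flow algorithm of Chen et al.~\cite{CKLPPS}. We rely on R\"acke's hierarchical decomposition~\cite{Raecke}. Haqi and Oveis Gharan~\cite{HO} also pair terminals greedily along such a decomposition, in order to obtain thin matchings. Antoniadis et al.~\cite{AIKMNPS} buy capacity by sampling from a fractional routing. The proof of \Cref{lem:uniform} is Maurey's empirical method, as used for margin bounds by Schapire et al.~\cite{SFBL}. Finally, we handle numbers of very different magnitude with two techniques from online network design. \Cref{lem:ordered} adapts the girth argument of Awerbuch, Azar, and Bartal~\cite{AAB}, and \Cref{lem:rebuild} adapts the moat arguments of Berman and Coulston~\cite{BC} and Qian and Williamson~\cite{QW}.

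\section{Preliminaries}

Graphs may have parallel arcs but no loops. Paths, cycles, and cuts ignore the orientation. We assume that $n=\abs V\leq2m$ and, after adding pendant arcs, that $m$ exceeds a suitable constant. All input numbers are rational, $\log$ denotes the binary logarithm, and hidden constants may depend on $r$.

\subsection{Flows and Cuts}

A \emph{flow} is any vector $f\in\R^A$. Its \emph{balance} is $\Gamma f$, where $\Gamma$ is the node-arc incidence matrix. We call $f$ a \emph{circulation} if $\Gamma f=0$ and a \emph{unit flow} if $\Gamma f=\one_s-\one_t$. For a vector $b$ and a set $S$ we write $b(S)=\sum_{i\in S}b_i$. The \emph{cost} of a flow is $\gamma(f)\coloneqq\gamma(\supp f)$. Given capacities $u\in\R^A_{>0}$, its \emph{congestion} is $\max_a\abs{f_a}/u_a$. The set of arcs with exactly one end in $S\subseteq V$ is denoted by $\delta(S)$.

We use three textbook facts.
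\begin{itemize}
\item Every flow has a \emph{conformal} decomposition into paths and cycles, that is, one without cancellation. In particular, an acyclic unit flow satisfies $\abs{f_a}\leq1$ for all $a$.
\item Every circulation is a convex combination of integral circulations that arise from it by rounding each entry up or down.
\item A vector $b$ with $b(V)=0$ is the balance of a flow in $X\subseteq A$ of congestion at most $\kappa$ if and only if $\abs{b(S)}\leq\kappa\,u(\delta(S)\cap X)$ for all $S\subseteq V$. We call this the \emph{cut condition}. A maximum flow computation finds such a flow.
\end{itemize}
Up to a polylogarithmic loss, it suffices to check few cuts, even for multicommodity flows.

\begin{lemma}[R\"acke~\cite{Raecke}]\label{lem:raecke}
For every capacitated undirected graph on $n$ nodes there is a laminar family $\Tc$ of at most $2n$ node sets with the following property. Suppose that demands between pairs of nodes are given, and that each $S\in\Tc$ separates a total demand of at most $u(\delta(S))$. Then all demands can be routed simultaneously by a fractional multicommodity flow of congestion $O(\log^3n)$.
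\end{lemma}

\begin{corollary}\label{cor:pairing}
Let $b(V)=0$ and $\abs{b(S)}\leq u(\delta(S))$ for all $S\in\Tc$. Then the positive part of $b$ can be paired with its negative part so that the resulting demands can be routed simultaneously with congestion $O(\log^3n)$. If all entries of $b$ are multiples of $K$, all demands can be chosen to have size $K$.
\end{corollary}

\begin{proof}
Process the sets of $\Tc\cup\{V\}$ by increasing size. Inside each set, pair as much of the remaining supply and demand as possible. Each $S\in\Tc$ then separates a demand of exactly $\abs{b(S)}$, so \Cref{lem:raecke} applies.
\end{proof}

\subsection{Energy}

Let $p\coloneqq r+1\geq2$. We call $\rho_a=y_a^{-r}$ the \emph{resistance} of arc $a$ and $\En(f)=\sum_a\rho_a\abs{f_a}^p$ the \emph{energy} of $f$. By Thomson's principle (see~\cite[Section~2.2]{KPSS}),
\[
R^y_{s,t}=\min\{\En(f): f\text{ is a unit flow with }\supp f\subseteq\supp y\}.
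\]
Parallel arcs thus behave like one arc whose conductance is their sum. The following estimate is the basis of iterative refinement~\cite{AKPS}.

\begin{lemma}\label{lem:bregman}
There is an integer $C_p\geq1$ such that, for all $\phi,x\in\R$ and $q=\abs\phi^{p-2}x^2+\abs x^p$,
\begin{align}
q/C_p&\leq\abs{\phi+x}^p-\abs\phi^p-p\abs\phi^{p-2}\phi x\leq C_p\,q,\label{eq:taylor}\\
q/C_p&\leq\abs\phi^p+\abs{\phi+x}^p-2\abs{\phi+x/2}^p.\label{eq:midpoint}
\end{align}
\end{lemma}

\begin{proof}
The cases $\phi=0$ and $x=0$ are immediate. Otherwise we may take $\phi=1$ by homogeneity and symmetry. By strict convexity, the quotient of either expression by $q$ is a positive continuous function of $x\neq0$. It has positive finite limits for $x\to0$ and for $x\to\pm\infty$.
\end{proof}

\section{Generating Sets of Circulations}\label{sec:library}

In this section $G$ has costs $\gamma\geq0$ and capacities $u>0$, and potentials play no role. For a finite set $\Hc$ of circulations, let
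\[
\norm g_\Hc\coloneqq\min\Bigl\{\sum_{h\in\Hc}\abs{z_h}\,\gamma(h)\ :\ g=\sum_{h\in\Hc}z_hh\Bigr\},
\]
with value $\infty$ if $g$ is not in the span of $\Hc$. This function is absolutely homogeneous and subadditive, and it can only decrease when $\Hc$ grows.

\begin{theorem}\label{thm:library}
There is an integer $\alpha=2^{O(\sqrt{\log m\log\log m})}$ such that a set $\Hc$ of polynomially many circulations with the following properties can be computed in expected polynomial time.
\begin{enumerate}[(a)]
\item Every $h\in\Hc$ has congestion at most $\alpha$ and cost at most $\alpha$.
\item Every circulation $g$ with congestion at most $1$ and cost at most $1$ satisfies $\norm g_\Hc\leq\alpha$.
\end{enumerate}
\end{theorem}

In \Cref{subsec:range} we split $g$ into circulations whose entries lie in a polynomial range. In \Cref{subsec:routes} we split these further into nested bundles of paths. \Cref{subsec:sampling} provides a rounding procedure, and \Cref{subsec:library-proof} uses it to build $\Hc$ one nesting level at a time.

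\subsection{Reduction to a Polynomial Range}\label{subsec:range}

An arc of large capacity may serve flows of many different magnitudes, and we cannot afford to pay for it once per magnitude. The next lemma supplies cheap detours for the small flows.

\begin{lemma}\label{lem:ordered}
Let $H\subseteq A$ be ordered arbitrarily. For $a\in H$, let $P_a$ be a cheapest path between the ends of $a$ that uses only earlier arcs of $H$, and let $P_a=\emptyset$ if there is none. Then $\sum_{a\in H}\gamma(P_a)=O(\log^2m)\,\gamma(H)$.
\end{lemma}

\begin{proof}
Paths of cost at most $\gamma(H)/m$ contribute at most $\gamma(H)$. The other arcs fall into $O(\log m)$ groups of the form $\{a:D<\gamma(P_a)\leq2D\}$. Fix one group, and let $\ell=2\lceil\log n\rceil+2$ and $d=D/(5\ell)$. It suffices to show that the group has at most $3\gamma(H)/d$ arcs.

At most $\gamma(H)/d$ arcs of the group cost more than $d$. Process the others in order, regarding every arc as a segment whose length is its cost. When $a$ is processed, distances refer to the arcs of $H$ before $a$. Assign each end of $a$ to a \emph{center} within distance $2d$, declaring the end itself a center if there is none. The ball of radius $d$ around a new center has total length at least $d$, since $P_a$ starts there. It is disjoint from the balls of earlier centers, since distances only decrease. Hence there are at most $\gamma(H)/d$ centers.

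For each processed arc, join the centers of its ends by an auxiliary edge. Suppose that these edges contain a cycle of length at most $\ell$, possibly a loop, and let $a$ be the last arc represented on it. Then the ends of $a$ are connected by earlier arcs at cost at most $(\ell-1)d+2\ell\cdot2d<D$, a contradiction. A multigraph on at most $n$ nodes with at least twice as many edges as nodes has a subgraph of minimum degree at least $3$, and hence a cycle of length at most $\ell$. So there are at most $2\gamma(H)/d$ auxiliary edges.
\end{proof}

Let $M\coloneqq2m^3$. The \emph{class} of arc $a$ is $\lfloor\log_Mu_a\rfloor$. We call $M^i$ a \emph{scale} if some arc has class $i$. There are at most $m$ scales.

\begin{lemma}\label{lem:range}
Every circulation $g$ of congestion at most $1$ can be written as $g=\sum_kz_kg_k$ with $z_k\geq0$ and $\sum_kz_k\gamma(g_k)=O(\log^2m)\,\gamma(g)$. Here each $g_k$ is a circulation in $\supp g$ of congestion at most $3$, and for some scale $\lambda$ the entries of $g_k/\lambda$ are integers of absolute value less than $M^2$.
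\end{lemma}

\begin{proof}
Order $H=\supp g$ by non-increasing capacity and define $P_a$ as in \Cref{lem:ordered}. We process the nonempty classes in increasing order and maintain a remainder $g'$, initially $g$. After $k$ steps, $g'$ is a circulation in $H$ that vanishes on the processed classes and has congestion at most $1+k/m\leq2$.

Consider class $i$. Let $N_i$ be the set of arcs of $H$ of class $i$ or $i+1$. Let $S_i$ be the set of arcs of class at least $i+2$ that lie on $P_a$ for some $a\in N_i$. In a conformal decomposition of $g'$, let $h$ be the sum of the cycles that contain an arc of class $i$. Then $\abs{h_a}\leq2mM^{i+1}$ for all $a$.

Starting from $h$, go through the arcs $a\in N_i$ from last to first, and cancel the current value on $a$ by subtracting a multiple of the cycle formed by $a$ and $P_a$. If that value is nonzero, the path exists, because $a$ is then the last arc in the support of a circulation. The subtracted cycles sum to a circulation in $N_i\cup S_i$ that agrees with $h$ on $N_i$. Cancel its flow cycles inside $S_i$, and call the result $h^i$. The restriction of $h^i$ to $S_i$ is acyclic, so
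\[
\abs{h^i_a}\leq\sum_{a'\in N_i}\abs{h_{a'}}\leq2m^2M^{i+1}=M^{i+2}/m\qquad\text{for all }a.
\]
Replace $g'$ by $g'-h^i$. This clears class $i$, increases no absolute value on $N_i$, and changes each $a\in S_i$ by at most $u_a/m$. The invariant is therefore preserved, and $h^i$ has congestion at most $2$.

At the end $g=\sum_ih^i$, and $\sum_i\gamma(h^i)\leq2\gamma(H)+2\sum_a\gamma(P_a)=O(\log^2m)\gamma(g)$. Write each $h^i$ as a convex combination of circulations obtained by rounding its entries to multiples of $M^i$. These have the required properties, since $u_a\geq M^i$ on $\supp h^i$.
\end{proof}

\subsection{Existence of Route Decompositions}\label{subsec:routes}

Fix a scale $\lambda$, and set
\[
J\coloneqq\bigl\lceil\sqrt{\log m/\log\log m}\,\bigr\rceil,\qquad K\coloneqq\lceil M^{2/J}\rceil.
\]
Then $K^J\geq M^2$, and both $K$ and $(\log m)^J$ are $2^{O(\sqrt{\log m\log\log m})}$.

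We define links and routes of level $j\geq0$ recursively. A \emph{link} of level $j$ from $v$ to $w\neq v$ is one of the following:
\begin{itemize}
\item an \emph{arc link}, that is, an arc between $v$ and $w$ carrying $\lambda K^j$ units from $v$ to $w$;
\item for $j\geq1$, a \emph{bundle} of $K$ routes of level $j-1$ from $v$ to $w$.
\end{itemize}
A \emph{route} of level $j$ from $v$ to $w$ is a sequence of at most $n$ links of level $j$ that form a walk from $v$ to $w$. It is \emph{closed} if $v=w$.

A link, a route, or a multiset of these expands into a multiset of arc links. For such an object $Q$, its \emph{flow} $f^Q$ is the sum of the flows of these arc links. Its \emph{load} is the vector obtained by summing their absolute values, and its \emph{weight} $\omega(Q)$ is the sum of their costs, counted with multiplicity. For a link or route of level $j$ from $v$ to $w$ we have $\Gamma f^Q=\lambda K^j(\one_v-\one_w)$.

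\begin{lemma}\label{lem:routes}
There is an integer $\sigma=K(\log m)^{O(J)}$ with the following property. Let $g$ be a circulation such that the entries of $g/\lambda$ are integers of absolute value less than $K^J$. Then $g$ is the sum of the flows of closed routes of levels less than $J$. Each of them has load at most $\sigma\abs{g_a}$ on every arc $a$, and their total weight is at most $\sigma\gamma(g)$.
\end{lemma}

\begin{proof}
Write each $\abs{g_a}/\lambda$ in base $K$. Let $\mathcal D_j$ contain as many level-$j$ arc links on $a$, directed like $g_a$, as the $j$-th digit indicates. Then $g=\sum_{j<J}f^{\mathcal D_j}$, the loads of the $\mathcal D_j$ sum to $\abs g$, and we have $\abs{\mathcal D_j}\leq Km$ and $\omega(\mathcal D_j)\leq K\gamma(g)$.

We construct multisets $\Lc_j$ of at most $2Km$ links of level $j$ such that $f^{\Lc_j}$ has the same balance as $\sum_{i\leq j}f^{\mathcal D_i}$. Let $\Lc_0=\mathcal D_0$. Given $\Lc_j$, view it as a digraph on $V$ with unit capacities, and let $b$ be the balance of its all-ones flow. Since $g$ is a circulation, $\lambda K^jb=-\Gamma\sum_{i>j}f^{\mathcal D_i}$. Hence the entries of $b$ are multiples of $K$, and $b=0$ if $j=J-1$.

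By \Cref{cor:pairing}, $b$ splits into at most $\abs{\Lc_j}/K$ demands of size $K$ that can be routed simultaneously in $\Lc_j$ with congestion $O(\log^3n)$. For each demand, draw $K$ simple paths independently from its fractional routing. The number of links is polynomial in $m$. So by the Chernoff bound there is an outcome in which every link lies on at most $C=O(\log^3m)$ paths, where $C\geq2$ is an integer. The paths of one demand form a bundle of level $j+1$. Let $\mathcal B_{j+1}$ be the multiset of these bundles, and let $\Lc_{j+1}=\mathcal B_{j+1}\cup\mathcal D_{j+1}$. By induction, $\Lc_j$ has load at most $C^j\abs g$ and weight at most $2C^jK\gamma(g)$.

In the digraph $\Lc_j$, the all-ones flow minus the chosen paths is an integral circulation with entries of absolute value at most $C+1$. It decomposes into simple cycles that use each link at most $C+1$ times in total. These cycles are closed routes of level $j$, and their flows sum to $f^{\Lc_j}-f^{\mathcal B_{j+1}}$. Each has load at most $C^j\abs g$, and their total weight is at most $(C+1)\omega(\Lc_j)$. Since $\mathcal B_J=\emptyset$, the sum over all $j<J$ telescopes to $g$. Thus $\sigma=8KC^J$ suffices.
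\end{proof}

\subsection{Sampling Circulations}\label{subsec:sampling}

We will replace a fractional combination of circulations by random samples of small cost. The difficulty is that many circulations may cancel on an arc, so that the sampling error far exceeds its capacity. We show that the arcs of a first sample suffice to reroute the error of later samples. This requires a variance bound that holds for all cuts at once.

\begin{lemma}\label{lem:uniform}
Let $v_1,\dots,v_N\in[-1,1]^U$ with $N,\abs U\leq m$, and let $\xi_1,\dots,\xi_N$ be independent $0/1$ variables with means $z_1,\dots,z_N$. With probability at least $1-1/m$, all $x\in\R^U$ satisfy
\[
\sum_iz_i\ip{v_i}x^2\leq O(\log^3m)\Bigl(\norm x_1+\sum_i\xi_i\abs{\ip{v_i}x}\Bigr)^2.
\]
\end{lemma}

\begin{proof}
For $\theta\in\{2^{-1},2^{-2},\dots,2^{-\lceil\log m\rceil}\}$, let $k=\lceil32\theta^{-2}\ln(4m)\rceil$. Let $\mathcal N_\theta$ be the set of averages of $k$ vectors from $\{0\}\cup\{\pm\one_a:a\in U\}$, so that $\abs{\mathcal N_\theta}\leq(2m+1)^k$. For $\tilde x\in\mathcal N_\theta$, let $I(\tilde x)=\{i:\abs{\ip{v_i}{\tilde x}}>\theta/2\}$. For any fixed index set $I$, Markov's inequality gives
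\[
\Pr[\xi(I)\leq4/\theta]\leq e^{4/\theta}\,\mathbb E\,e^{-\xi(I)}\leq e^{4/\theta-z(I)/2}.
\]
By a union bound, with probability at least $1-1/m$ all $\theta$ and all $\tilde x\in\mathcal N_\theta$ satisfy
\begin{equation}\label{eq:net}
\xi(I(\tilde x))\leq4/\theta\ \Longrightarrow\ z(I(\tilde x))\leq8/\theta+2k\ln(2m+1)+4\ln m=O(\theta^{-2}\log^2m).
\end{equation}

Assume~\eqref{eq:net}, and scale a given $x\neq0$ so that $\norm x_1+\sum_i\xi_i\abs{\ip{v_i}x}=1$. Then $x$ is the mean of a distribution on $\{0\}\cup\{\pm\one_a\}$. By Hoeffding's inequality, the average of $k$ independent samples has, with probability at least $1/2$, all $N$ inner products within $\theta/4$ of those of $x$. So some $\tilde x\in\mathcal N_\theta$ satisfies
\[
\{i:\abs{\ip{v_i}x}>\theta\}\subseteq I(\tilde x)\subseteq\{i:\abs{\ip{v_i}x}>\theta/4\}.
\]
The second inclusion gives $\xi(I(\tilde x))\leq4/\theta$. By~\eqref{eq:net} and the first inclusion, the indices with $\theta<\abs{\ip{v_i}x}\leq2\theta$ contribute $O(\log^2m)$ to $\sum_iz_i\ip{v_i}x^2$. Sum over $\theta$. The remaining indices have $\abs{\ip{v_i}x}\leq1/m$ and contribute at most $1$.
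\end{proof}

\begin{lemma}\label{lem:sampling}
Let $h_1,\dots,h_N$ with $N\leq m$ be circulations of congestion and cost at most $\kappa$. Let $f^0$ be a flow and $z\in\R^N$ such that $f^0+\sum_iz_ih_i$ has congestion at most $\kappa$. Let $W=\gamma(f^0)+\sum_i\abs{z_i}\gamma(h_i)$, and obtain $z'$ by rounding $z$ towards zero to multiples of $1/m$. In expected polynomial time one can find flows $Y_1,\dots,Y_m$ with balance $\Gamma f^0$ such that
\begin{enumerate}[(a)]
\item their average is $f^0+\sum_iz'_ih_i$,
\item each has congestion $O(\kappa\log^6m)$ and cost $O(W+\kappa\log m)$,
\item their average cost is $O(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After changing signs we may assume $z\geq0$. The flow $F=f^0+\sum_iz'_ih_i$ has congestion at most $2\kappa$. Let
\[
U=\supp f^0\cup\Bigl\{a:\sum_{i\,:\,a\in\supp h_i}z'_i\geq1\Bigr\},
\]
so that $\gamma(U)\leq W$. For any flow $h$, let $h^{\rm in}$ and $h^{\rm out}$ be its restrictions to $U$ and $A\setminus U$. Let $b_i=\Gamma h_i^{\rm in}=-\Gamma h_i^{\rm out}$. If $z'_i\geq1$, then $h_i^{\rm out}=0$. From now on, $i$ ranges only over the indices with $z'_i<1$. We have $F^{\rm out}=\sum_iz'_ih_i^{\rm out}$.

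\emph{The samples.} Draw independent $0/1$ variables $\xi_{i0}$ with means $z'_i$, and let
\[
X=U\cup\bigcup_{i\,:\,\xi_{i0}=1}\supp h_i.
\]
Independently of this, and independently for each $i$, choose $(\xi_{i1},\dots,\xi_{im})$ uniformly among the $0/1$ vectors with exactly $mz'_i$ ones. For fixed $k$, the variables $\xi_{ik}$ are again independent with means $z'_i$. By Markov's inequality, $\gamma(X)\leq11W$ with probability at least $9/10$. By the Chernoff bound, with probability at least $1-1/m$ we have, for all $k\in\{0,\dots,m\}$ and $a\notin U$,
\begin{equation}\label{eq:chernoff}
\sum_{i\,:\,a\in\supp h_i}\xi_{ik}=O(\log m)\qquad\text{and}\qquad\sum_i\xi_{ik}\gamma(h_i)=O(W+\kappa\log m).
\end{equation}

\emph{The variance across a cut.} For $S\subseteq V$, let $\mathrm{cap}(S)=\kappa\,u(\delta(S)\cap X)$. Define $v_i\in[-1,1]^U$ by $v_{ia}=h_{ia}/(\kappa u_a)$. Define $x^S\in\R^U$ to be $\kappa u_a$ on arcs leaving $S$, $-\kappa u_a$ on arcs entering $S$, and $0$ elsewhere. Then $b_i(S)=\ip{v_i}{x^S}$, and so $\abs{b_i(S)}\leq\norm{x^S}_1\leq\mathrm{cap}(S)$. The number $\abs{b_i(S)}$ is also the net flow of $h_i^{\rm out}$ across the cut. Hence~\eqref{eq:chernoff} for $k=0$ gives $\sum_i\xi_{i0}\abs{b_i(S)}=O(\log m)\,\mathrm{cap}(S)$. If the event of \Cref{lem:uniform} also occurs, then
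\begin{equation}\label{eq:variance}
\sum_iz'_i\,b_i(S)^2=O(\log^5m)\,\mathrm{cap}(S)^2\qquad\text{for all }S\subseteq V.
\end{equation}

\emph{Rerouting the errors.} Fix an outcome of the $\xi_{i0}$ that satisfies~\eqref{eq:variance}, and let $\Tc$ be the family of \Cref{lem:raecke} for $(V,X)$. For $k\geq1$, let $d_k=\sum_i(\xi_{ik}-z'_i)b_i$. Each $d_k(S)$ is a sum of independent centered terms bounded by $\mathrm{cap}(S)$, and its variance is bounded by~\eqref{eq:variance}. By Bernstein's inequality, with probability at least $1-1/m$,
\[
\abs{d_k(S)}=O(\log^3m)\,\mathrm{cap}(S)\qquad\text{for all }S\in\Tc\text{ and all }k.
\]
By \Cref{cor:pairing}, each $d_k$ is then the balance of a flow $e_k$ in $X$ of congestion $O(\kappa\log^6m)$. The average $\bar e$ of these flows is a circulation, because $\sum_kd_k=0$. Set
\[
Y_k\coloneqq F^{\rm in}+\sum_i\xi_{ik}h_i^{\rm out}+e_k-\bar e.
\]
Its balance is $\Gamma F^{\rm in}-\sum_iz'_ib_i=\Gamma F=\Gamma f^0$, and the average of the $Y_k$ is $F$. Moreover, $\gamma(Y_k)\leq\gamma(X)+\sum_i\xi_{ik}\gamma(h_i)$. This gives~(c), and together with~\eqref{eq:chernoff} we obtain~(b).

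All events occur together with probability at least $1/2$. The algorithm does not need $\Tc$. It looks for the $e_k$ by maximum flow computations, checks (b) and (c), and starts again if anything fails.
\end{proof}

\subsection[Proof of Theorem 4]{Proof of \Cref{thm:library}}\label{subsec:library-proof}

Multiply all capacities by $3\sigma$ and divide all costs by $\sigma$, keeping the original scales. In these new units, call a link or route \emph{admissible} if its load is at most $u$ and its weight is at most $1$. The parts of an admissible object are admissible. By \Cref{lem:range,lem:routes}, every $g$ as in \Cref{thm:library}(b) can be written as
\begin{equation}\label{eq:decomposition}
g=\sum_Pz_Pf^P\qquad\text{with}\qquad z_P\geq0,\quad\sum_Pz_P\,\omega(P)=O(\log^2m),
\end{equation}
where each $P$ is an admissible closed route of level less than $J$ for some scale.

Fix a scale $\lambda$. Let $L=\Theta(\log^6m)$ be a sufficiently large integer, and let $\alpha_j=L^{j+1}$. Starting from $\Hc_{-1}=\emptyset$, we compute sets of circulations $\Hc_0\subseteq\dots\subseteq\Hc_{J-1}$. For some node pairs we also compute a \emph{reference flow} $F^j_{vw}$ with balance $\lambda K^j(\one_v-\one_w)$, where always $F^j_{vv}=0$. Writing $\norm\cdot_j$ for $\norm\cdot_{\Hc_j}$, we maintain two invariants.
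\begin{enumerate}[({I}1)]
\item Every $h\in\Hc_j$ has congestion and cost at most $\alpha_j$.
\item If $P$ is an admissible route of level $j$ from $v$ to $w$, then $F^j_{vw}$ is defined and
\[
\gamma(F^j_{vw})+\norm{f^P-F^j_{vw}}_j\leq\alpha_j\,\omega(P).
\]
\end{enumerate}

\subparagraph*{Construction of level $j$.}
We first collect \emph{connectors} from $v$ to $w$, which are flows with balance $\lambda K^j(\one_v-\one_w)$. The flow of every admissible arc link of level $j$ is a connector. If $j\geq1$, $v\neq w$, and $F^{j-1}_{vw}$ is defined, we also solve the linear program
\begin{equation}\label{eq:lp}
W_{vw}=\gamma(F^{j-1}_{vw})+\min\Bigl\{\sum_{h\in\Hc_{j-1}}\abs{z_h}\gamma(h)\ :\ -u\leq KF^{j-1}_{vw}+\sum_{h\in\Hc_{j-1}}z_hh\leq u\Bigr\}.
\end{equation}
Suppose that it is feasible and $W_{vw}\leq\alpha_{j-1}$. Fixing the vector $\sum_hz_hh$ of an optimal solution and passing to a basic solution leaves at most $m$ nonzero coefficients. We apply \Cref{lem:sampling} with $f^0=KF^{j-1}_{vw}$ and $\kappa=\alpha_{j-1}$, and we add the flows $Y_1,\dots,Y_m$ as connectors. Every connector has cost $O(\alpha_{j-1}\log m)$ and congestion at most some integer $\kappa'=O(\alpha_{j-1}\log^6m)$.

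Let $d(v,w)$ be the least total cost of a sequence of connectors leading from $v$ to $w$. If there is such a sequence, every cut between $v$ and $w$ separates the ends of one of its connectors. By the cut condition, the union of their supports carries a flow of value $\lambda K^j$ from $v$ to $w$ with congestion at most $\kappa'$. We take this flow as $F^j_{vw}$, so that $\gamma(F^j_{vw})\leq d(v,w)$.

To obtain $\Hc_j$, we add to $\Hc_{j-1}$ all circulations of cost at most $\alpha_j$ that have one of the forms
\[
Y-F^j_{vw}\quad\text{for a connector $Y$ from $v$ to $w$},\qquad\qquad F^j_{vv'}+F^j_{v'w}-F^j_{vw}.
\]
We call those of the second form \emph{triangles}. Since $3\kappa'\leq\alpha_j$, invariant (I1) holds. A circulation of the first form costs at most $2\gamma(Y)\leq\alpha_j$, so all of these are added.

\subparagraph*{Verification of (I2).}
We claim that every admissible link $Q$ of level $j$ from $v$ to $w$ satisfies
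\begin{equation}\label{eq:link}
d(v,w)+\norm{f^Q-F^j_{vw}}_j=O(\alpha_{j-1})\,\omega(Q).
\end{equation}
This is clear for an arc link, whose flow is a connector. Let $Q$ be a bundle of routes $P_1,\dots,P_K$. Then $f^Q-KF^{j-1}_{vw}=\sum_k(f^{P_k}-F^{j-1}_{vw})$, so (I2) for level $j-1$ yields
\[
\gamma(F^{j-1}_{vw})+\norm{f^Q-KF^{j-1}_{vw}}_{j-1}\leq\alpha_{j-1}\,\omega(Q).
\]
Since $\abs{f^Q}\leq u$, program~\eqref{eq:lp} is feasible and $W_{vw}\leq\alpha_{j-1}\omega(Q)\leq\alpha_{j-1}$. The connectors $Y_1,\dots,Y_m$ were therefore created, and $d(v,w)=O(W_{vw})$ by \Cref{lem:sampling}(c). Let $\bar Y$ be their average. Then
\[
f^Q-F^j_{vw}=\bigl(f^Q-KF^{j-1}_{vw}\bigr)-\bigl(\bar Y-KF^{j-1}_{vw}\bigr)+\frac1m\sum_k\bigl(Y_k-F^j_{vw}\bigr).
\]
By \Cref{lem:sampling}(a) and~(c), the three terms have norms at most $\alpha_{j-1}\omega(Q)$, $W_{vw}$, and $O(W_{vw})$, respectively. This proves~\eqref{eq:link}.

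Now let $P$ be an admissible route with links $Q_1,\dots,Q_\ell$ and nodes $v_0,\dots,v_\ell$. By~\eqref{eq:link},
\[
D\coloneqq\sum_id(v_{i-1},v_i)=O(\alpha_{j-1})\,\omega(P).
\]
In particular, $F^j_{v_0v_\ell}$ is defined and costs at most $D$. Recursive halving of the walk writes $\sum_iF^j_{v_{i-1}v_i}-F^j_{v_0v_\ell}$ as a sum of triangles, one for each subwalk that is split. The triangle of a subwalk costs at most twice the part of $D$ contributed by that subwalk. This is at most $2D\leq\alpha_j$, so the triangle belongs to $\Hc_j$. Each link lies in at most $\lceil\log n\rceil$ of these subwalks. Therefore
\[
\norm{f^P-F^j_{v_0v_\ell}}_j\leq\sum_i\norm{f^{Q_i}-F^j_{v_{i-1}v_i}}_j+2D\lceil\log n\rceil=O(\alpha_{j-1}\log m)\,\omega(P),
\]
and (I2) follows for large enough $L$.

\subparagraph*{The final set.}
Let $\Hc$ be the union of the sets $\Hc_{J-1}$ over all scales. By (I2), every admissible closed route satisfies $\norm{f^P}_\Hc\leq L^J\omega(P)$. By~\eqref{eq:decomposition}, $\norm g_\Hc=O(L^J\log^2m)$. Returning to the original units proves (a) and (b) with $\alpha=O(\sigma L^J\log^2m)=2^{O(\sqrt{\log m\log\log m})}$.

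Each level solves at most $n^2$ linear programs and adds $O(n^3+n^2m)$ circulations. By the integrality of maximum flows, the common denominator of all flows grows by a factor of at most $m^2$ per level. The expected running time is thus polynomial.\qed

\section{Network Design on General Graphs}\label{sec:general}

We now turn to the approximation algorithm. It is always correct, and only its running time is random.

\begin{theorem}\label{thm:main}
Fix $r\geq1$, and consider a feasible instance of Problem~\eqref{eq:problem} with optimal value $\mathrm{OPT}$.
\begin{enumerate}[(a)]
\item For $\varepsilon\in(0,1)$, one can compute conductances $0\leq y\leq\bar y$ with $R^y_{s,t}\leq(1+\varepsilon)B$ and cost at most $2^{O(\sqrt{\log m\log\log m})}\,\mathrm{OPT}$. The expected running time is polynomial in the input size and $\log(1/\varepsilon)$.
\item For $r=1$, the same cost bound can be achieved with $R^y_{s,t}\leq B$ in expected polynomial time.
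\end{enumerate}
\end{theorem}

\begin{remark}
For $r=2$, parallel paths with resistances $1/k_1,\dots,1/k_\ell$ have effective resistance $(\sum_i\sqrt{k_i})^{-2}$. Deciding exact feasibility thus contains the sum-of-square-roots problem, for which no polynomial algorithm is known. This is the reason for the tolerance in~(a).

Like~\cite[Remark~8]{KPSS}, we describe the algorithm as if powers were evaluated exactly. For integral $r$, all numbers involved are rationals of polynomial length. For other $r$, the flows remain rational, and it suffices to evaluate energies and their derivatives to polynomially many bits, at the expense of constant factors in the estimates below.
\end{remark}

In \Cref{subsec:descent,subsec:rebuild,subsec:discrete} we treat the \emph{discrete problem}, in which each arc has a cost $\gamma_a\geq0$ and a given resistance $\rho_a\geq0$. We are also given a number $Z>0$, and we assume that there is an acyclic unit flow $f^*$ with
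\begin{equation}\label{eq:promise}
\En(f^*)\leq B\qquad\text{and}\qquad\gamma(X^*)\leq Z,\quad\text{where }X^*\coloneqq\supp f^*.
\end{equation}
The algorithm does not know $f^*$. Let $R(X)$ be the least energy of a unit flow in $X\subseteq A$. A \emph{state} is a pair $(X,f)$ in which $f$ is an acyclic unit flow in $X$. We cancel flow cycles whenever they appear, which increases neither the energy nor the support. \Cref{subsec:main-proof} reduces Problem~\eqref{eq:problem} to the discrete problem.

\subsection{Decreasing the Energy}\label{subsec:descent}

For a state $(X,f)$, let $w=-\nabla\En(f)$, $q_a(x)=\rho_a(\abs{f_a}^{p-2}x^2+\abs x^p)$, and $q(g)=\sum_aq_a(g_a)$. By~\eqref{eq:taylor},
\begin{equation}\label{eq:expansion}
q(g)/C_p\leq\En(f+g)-\En(f)+\ip wg\leq C_p\,q(g).
\end{equation}
We have $q_a(\theta x)\leq\theta^2q_a(x)$ for $0\leq\theta\leq1$, and $q_a(\theta x)\leq\theta^pq_a(x)$ for $\theta\geq1$. For $\eta>0$, let $u_a(\eta)$ be the largest $x\in(0,2]$ with $q_a(x)\leq\eta$, rounded up to a power of two. Then $q_a(u_a(\eta))\leq2^p\eta$.

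\begin{lemma}\label{lem:descent}
There is $\beta=2^{O(\sqrt{\log m\log\log m})}$ with the following property. Let $(X,f)$ be a state, and let $\tau\in\R$ and $\eta>0$ with $\En(f)>\tau+\eta$. In expected polynomial time one can either certify that $R(X\cup X^*)>\tau$, or find a state $(X',f')$ with
\[
\En(f')\leq\tau+\eta\qquad\text{and}\qquad\gamma(X')\leq\gamma(X)+4\beta Z\Bigl(1+\ln\frac{\En(f)-\tau}\eta\Bigr).
\]
\end{lemma}

\begin{proof}
We describe one step from the current state $(X,f)$. Let $\Delta=\En(f)-\tau$ and $\ell=\lceil\log m\rceil$. Form an auxiliary graph with parallel copies $a_0,\dots,a_\ell$ of each arc $a$. Copy $a_k$ has capacity $u_a(2^k\Delta/m)$ and cost $(\gamma'_a+2^k/m)/4$, where $\gamma'_a=0$ for $a\in X$ and $\gamma'_a=\gamma_a/Z$ otherwise. Apply \Cref{thm:library} to this graph to obtain $\Hc$ and $\alpha$. For $h\in\Hc$, let $\zeta(h)$ be its auxiliary cost, and let $\bar h$ be the circulation in $G$ obtained by summing over the copies. We look for $h\neq0$ with $h\in\Hc$ or $-h\in\Hc$ such that
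\begin{equation}\label{eq:good}
\ip w{\bar h}\geq\frac{\Delta\,\zeta(h)}{C_p\,\alpha}.
\end{equation}

\emph{Such an $h$ exists if $R(X\cup X^*)\leq\tau$.} Let $f+g$ be an acyclic unit flow in $X\cup X^*$ with energy at most $\tau$. Then $\abs{g_a}\leq2$ for all $a$, and $\ip wg\geq\Delta+q(g)/C_p$ by~\eqref{eq:expansion}. If $q(g)>\Delta$, multiply $g$ by $\Delta/q(g)$. In either case we now have $q(g)\leq\Delta$ and $\ip wg\geq\Delta/C_p$.

Place each nonzero $g_a$ on the copy $a_k$ with the least $k$ such that $q_a(g_a)\leq2^k\Delta/m$. This respects the capacities, and $2^k/m\leq1/m+2q_a(g_a)/\Delta$. The resulting circulation therefore has auxiliary cost at most $(1+1+2)/4=1$. By \Cref{thm:library}(b), $g=\sum_hz_h\bar h$ with $\sum_h\abs{z_h}\zeta(h)\leq\alpha$, and~\eqref{eq:good} follows by averaging.

\emph{The step.} Let $h$ satisfy~\eqref{eq:good}, and let $\zeta=\zeta(h)\in[1/(4m),\alpha]$. If $a_k$ is the last copy of $a$ that $h$ uses, then $\abs{\bar h_a}\leq\alpha(\ell+1)\,u_a(2^k\Delta/m)$. Hence $q(\bar h)\leq\alpha'\Delta\zeta$ with $\alpha'=\lceil4(2\alpha(\ell+1))^p\rceil$. Let $\theta=1/(2C_p^2\alpha\alpha')$ and $\beta=2C_p\alpha/\theta$. By~\eqref{eq:expansion},
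\[
\En(f+\theta\bar h)\leq\En(f)-\frac{\theta\Delta\zeta}{C_p\alpha}+C_p\theta^2\alpha'\Delta\zeta=\En(f)-\frac{\Delta\zeta}\beta.
\]
We move to $(X\cup\supp\bar h,\,f+\theta\bar h)$. This adds at most $4\zeta Z$ to $\gamma(X)$ and multiplies $\Delta$ by at most $e^{-\zeta/\beta}$.

We repeat the step while $\Delta>\eta$. If no $h$ satisfies~\eqref{eq:good}, then $R(X\cup X^*)>\tau$ holds for the current set $X$, and hence for the initial one. Otherwise, let $\Delta_0$ be the initial value of $\Delta$. The values $\zeta$ of all steps but the last sum to at most $\beta\ln(\Delta_0/\eta)$, and the last is at most $\alpha\leq\beta$. This gives the cost bound. Since $\zeta\geq1/(4m)$, the number of steps is polynomial in either case.
\end{proof}

\subsection{Rebuilding the Network}\label{subsec:rebuild}

Used alone, \Cref{lem:descent} would give a ratio that grows with the number of bits of precision. To avoid this, we will discard the purchased arcs and rebuild a flow near the current one. The rebuilt flow may be very inaccurate, because repairing it costs only the logarithm of the error.

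\begin{lemma}\label{lem:rebuild}
Let capacities $u>0$ and a vector $b$ be given, and suppose that some flow $f^\circ$ with balance $b$ has congestion at most $1$ and cost at most $Z$. Then a flow with balance $b$, congestion $m^{O(\log m)}$, and cost $O(Z\log m)$ can be found in polynomial time.
\end{lemma}

\begin{proof}
Let $\lambda_1>\dots>\lambda_k$ be the distinct capacities, and let $\lambda_{k+1}=0$. Set $A_i=\{a:u_a\geq\lambda_i\}$ and $D_\ell=2^\ell Z/n$. We grow a set $X$, initially empty, in stages $i=1,\dots,k$. Every component of $(V,X)$ has a \emph{rank}, initially $0$. In stage $i$, distances refer to $(V,A_i)$, where arcs of $X$ have length $0$ and the other arcs have length $\gamma_a$. A component $C$ of rank $\ell$ is \emph{active} if $\abs{b(C)}>(n+1)^\ell m\lambda_{i+1}$. The stage applies the following rules until neither is applicable.
\begin{enumerate}
\item If, for some $\ell$, two components of rank at least $\ell$ have distance at most $2D_\ell$, add a shortest path between them to $X$. The merged component receives the largest rank of its parts.
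\item Otherwise, if there is an active component, choose one of least rank and increase its rank by one.
\end{enumerate}

\emph{Cost.} Suppose that Rule~2 raises the rank of $C$ from $\ell$ to $\ell+1$. For $0\leq d<D_\ell$, the set $S$ of nodes within distance $d$ of $C$ is a union of components. Since Rule~1 does not apply, all of them except $C$ have rank less than $\ell$, and so they are inactive. If $\ell=0$, there are no such components. In all cases it follows that $\abs{b(S)}>m\lambda_{i+1}$. Hence $f^\circ$ uses an arc of $\delta(S)\cap A_i$, and this arc is not in $X$.

Regard arcs as segments. The \emph{moat} of this rank increase is the set of points on arcs of $(\supp f^\circ\cap A_i)\setminus X$ at distance less than $D_\ell$ from $C$. We have just shown that it has total length at least $D_\ell$. It is disjoint from the moat of every earlier increase from $\ell$ to $\ell+1$. Indeed, the earlier component now lies in a component $C'\neq C$ of rank greater than $\ell$. Distances only decrease, so a common point would make Rule~1 applicable to $C$ and $C'$.

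There are thus at most $Z/D_\ell=n/2^\ell$ increases from rank $\ell$, and no rank exceeds $\log n+1$. Each use of Rule~1 with parameter $\ell$ decreases the number of components of rank at least $\ell$. So there are at most $2n/2^\ell$ such uses, and together they cost at most $4Z$. Summing over $\ell$ gives $\gamma(X)=O(Z\log m)$.

\emph{Congestion.} Let $\kappa=nm(n+1)^{\log n+1}$. For $S\subseteq V$, let $\lambda_{i+1}$ be the largest capacity in $\delta(S)\cap X$, with $i=k$ if this set is empty. If $i=0$, then $\abs{b(S)}\leq m\lambda_1$. Otherwise $S$ is a union of components present at the end of stage $i$. These were inactive, so $\abs{b(S)}\leq\kappa\lambda_{i+1}$. By the cut condition, $X$ carries a flow with balance $b$ and congestion at most $\kappa$.
\end{proof}

\subsection{Network Design with Discrete Conductance}\label{subsec:discrete}

\begin{lemma}\label{lem:discrete}
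Under assumption~\eqref{eq:promise}, a state $(X,f)$ with $\En(f)\leq(1+\varepsilon)B$ and $\gamma(X)=O(\beta Z\log^2m)$ can be found in expected time polynomial in the input size and $\log(1/\varepsilon)$.
\end{lemma}

\begin{proof}
Start with a cheapest $s$--$t$ path. It has cost at most $Z$ and energy at most $\sum_a\rho_a$. While the excess $\eta\coloneqq\En(f)-B$ of the current state $(X,f)$ is greater than $\varepsilon B$, perform a phase of three steps.

\emph{Step 1.} Apply \Cref{lem:descent} with target $\tau=B-\eta$ and accuracy $\eta$. If it returns a state, that state has energy at most $B$ and cost $\gamma(X)+O(\beta Z)$, and we stop. Otherwise we keep $(X,f)$ and know that $R(X\cup X^*)>B-\eta$. In particular, $(f+f^*)/2$ has energy greater than $B-\eta$. By~\eqref{eq:midpoint},
\[
q(f^*-f)/C_p\leq\En(f)+\En(f^*)-2\En\bigl((f+f^*)/2\bigr)\leq3\eta.
\]
Therefore $\abs{f^*_a-f_a}\leq u_a\coloneqq u_a(3C_p\eta)$ for every arc.

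\emph{Step 2.} Let $f^1$ be the restriction of $f$ to the arcs with $\abs{f_a}>u_a$. All these arcs belong to $X^*$. The flow $f^*-f^1$ thus has cost at most $Z$, and it satisfies $\abs{f^*-f^1}\leq2u$. Its balance $\one_s-\one_t-\Gamma f^1$ is known to the algorithm. \Cref{lem:rebuild} with capacities $2u$ yields a flow $f^2$ with the same balance. Then $f'=f^1+f^2$ is a unit flow of cost $O(Z\log m)$. The circulation $g=f'-f$ satisfies $\abs g\leq m^{O(\log m)}u$, and so $q(g)\leq m^{O(\log m)}\eta$.

If $\En(f-g)\leq B$, we stop with the unit flow $f-g$ in $X\cup\supp f'$. Otherwise, adding~\eqref{eq:expansion} for $g$ and $-g$ gives
\[
\En(f')\leq2\En(f)+2C_p\,q(g)-\En(f-g)\leq B+m^{O(\log m)}\eta.
\]

\emph{Step 3.} Discard $X$ and continue from $(\supp f',f')$. If the energy exceeds $B+\eta/2$, apply \Cref{lem:descent} with target $B$ and accuracy $\eta/2$. It must return a state, since $R(X^*)\leq B$. This state has excess at most $\eta/2$ and cost $O(\beta Z\log^2m)$.

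The cost bound after Step~3 does not depend on earlier phases. Every phase that does not stop halves the excess, so the number of phases is polynomial.
\end{proof}

If~\eqref{eq:promise} is false, we abort the algorithm as soon as a subroutine fails or a computed quantity violates its bound from the analysis. The expected running time then remains polynomial, and any state that is returned has energy at most $(1+\varepsilon)B$.

\subsection[Proof of Theorem 10]{Proof of \Cref{thm:main}}\label{subsec:main-proof}

We compare the output with an arbitrary feasible solution $y^*$, whose cost we denote by $Z^*$.

For a guess $Z>0$ we build a discrete instance with $O(m\log m)$ arcs. An arc with $c_a=0$ keeps its cost $\gamma_a$ and receives resistance $\bar y_a^{-r}$. For an arc with $c_a>0$, let $\hat y_a=\min\{\bar y_a,Z/c_a\}$ and $\ell=\lceil\log m\rceil$. We replace it by an arc of cost $\gamma_a$ and resistance $0$, in series with $\ell+1$ parallel arcs of conductances
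\[
\hat y_a/2,\ \hat y_a/4,\ \dots,\ \hat y_a/2^\ell,\ \hat y_a/2^\ell.
\]
A parallel arc of conductance $\mu$ has cost $c_a\mu$ and resistance $\mu^{-r}$. Every arc set of this instance yields conductances $y\leq\bar y$ with the same effective resistance and no larger cost. Conversely, if $Z^*\leq Z$, we may round each $y^*_a$ with $c_a>0$ up to a multiple of $\hat y_a/2^\ell$. This adds at most $Z/m$ per arc, so~\eqref{eq:promise} holds with $2Z$ in place of $Z$. If $Z^*\leq Z\leq2Z^*$, \Cref{lem:discrete} therefore gives the desired solution.

It remains to bound the range of guesses. Call an arc \emph{unbounded} if $\bar y_a=\infty$ and $c_a>0$. Let $y^1$ be $\lceil(m/(\varepsilon B))^{1/r}\rceil$ on unbounded arcs and equal to $\bar y$ elsewhere, and let $Z_1$ be its cost. An acyclic unit flow carries at most one unit per arc, so
\begin{equation}\label{eq:truncate}
R^{y^1}_{s,t}\leq R^{\bar y}_{s,t}+\varepsilon B\leq(1+\varepsilon)B.
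\end{equation}
If $Z^*\geq Z_1$, then $y^1$ is a valid output.

Let $y^0$ equal $\bar y$ on the arcs with $c_a=\gamma_a=0$ and vanish elsewhere. Define $\varepsilon'$ by $(1-\varepsilon')^{-p}=1+\varepsilon/2$. Choose $Z_0>0$ of polynomial encoding length that is less than every positive $\gamma_a$ and satisfies $B(Z_0/c_a)^r\leq(\varepsilon'/m)^p$ whenever $c_a>0$. If $Z^*\leq Z_0$, then the minimum-energy unit flow for $y^*$ carries at most $\varepsilon'/m$ on each arc outside $\supp y^0$. Deleting the flow paths through these arcs and rescaling shows that $R^{y^0}_{s,t}\leq(1+\varepsilon/2)B$. In this case \Cref{lem:discrete}, applied to the network $y^0$ with bound $(1+\varepsilon/2)B$ and accuracy $\varepsilon/3$, finds a valid output of cost zero.

We run this test, try all guesses $Z=2^iZ_0\leq2Z_1$ with $i\geq0$, and return the cheapest of the solutions found and $y^1$. This proves~(a).

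For~(b), let $r=1$. A finite effective resistance is then determined by a linear system, so it is a rational number of polynomial encoding length. We can thus choose $\varepsilon$, with $\log(1/\varepsilon)$ polynomial, such that $R^{y^0}_{s,t}\leq(1+\varepsilon)B$ implies $R^{y^0}_{s,t}\leq B$, and $R^{\bar y}_{s,t}<B$ implies $R^{\bar y}_{s,t}+\varepsilon B\leq B$. If $R^{\bar y}_{s,t}<B$, then $y^1$ is feasible by~\eqref{eq:truncate}. If $R^{\bar y}_{s,t}=B$, then the flow for $y^*$ avoids all unbounded arcs, since otherwise its energy under $\bar y$ would be less than $B$. So $y^1$ is feasible in this case too. This choice of $\varepsilon$ fixes the list of guesses. For each guess we run \Cref{lem:discrete} with an accuracy $\tilde\varepsilon$ of polynomial encoding length such that $R(X)\leq(1+\tilde\varepsilon)B$ implies $R(X)\leq B$ for all arc sets $X$ of that instance.\qed

\section{Complexity Results}\label{sec:complexity}

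We finally show that the ratio of \Cref{thm:main} cannot be improved by much. A \emph{relaxed $\varrho$-approximation} is a polynomial-time algorithm that, given a feasible instance, returns conductances $0\leq y\leq\bar y$ of cost at most $\varrho\cdot\mathrm{OPT}$ with $R^y_{s,t}\leq\varrho B$.

\begin{theorem}\label{thm:hard}
Fix $r\geq1$. The following statements hold for Problem~\eqref{eq:problem}, even if $c\equiv0$ and $\gamma=\bar y$.
\begin{enumerate}[(a)]
\item There is no relaxed $O(1)$-approximation unless $\mathsf P=\mathsf{NP}$.
\item For every $\varepsilon\in(0,1/2)$, there is no relaxed $2^{(\log m)^{1/2-\varepsilon}}$-approximation unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{(\log n)^{O(1)}})$.
\item For every $\varepsilon>0$ there is $\varepsilon'>0$ such that there is no relaxed $2^{\varepsilon'\sqrt{\log m/\log\log m}}$-approximation unless 3-SAT formulas of size $n$ can be decided in time $2^{O(n^\varepsilon)}$.
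\end{enumerate}
The same holds for randomized approximations, with bounded-error algorithms in the conclusions.
\end{theorem}

An instance of \emph{Label Cover} consists of a bipartite graph $(V_1\cup V_2,E)$ without isolated nodes, a label set $\Sigma$, and a relation $\Pi_e\subseteq\Sigma\times\Sigma$ for each edge. A labeling of the nodes \emph{satisfies} $e$ if the labels of its ends form a pair in $\Pi_e$. The PCP theorem and parallel repetition give the following.

\begin{lemma}[\cite{ALMSS,AS,Raz}]\label{lem:lc}
Given a 3-SAT formula of size $n_0$ and an integer $k\geq1$, one can construct a Label Cover instance in time $n_0^{O(k)}$ such that the following holds. If the formula is satisfiable, some labeling satisfies all edges. Otherwise, no labeling satisfies more than a $2^{-40k}$ fraction of the edges.
\end{lemma}

Fix such an instance, and let $\nu_v=\deg(v)/\abs E$. A \emph{$\theta$-arc} is an arc with $\gamma_a=\bar y_a=\theta$ and $c_a=0$. For a flow $f$ in a network of such arcs, let $\Psi(f)=\gamma(f)+\En(f)$, where the energy refers to the conductances $\bar y$. A $\theta$-arc carrying $x\neq0$ units contributes $\theta(1+\abs{x/\theta}^p)$ to $\Psi$. A \emph{$\theta$-copy} of a network has all costs and conductances multiplied by $\theta$. The flow $\theta f$ in a $\theta$-copy has $\theta$ times the cost and $\theta$ times the energy of $f$.

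We define networks $N_0,\dots,N_k$. The network $N_0$ is a single $1$-arc $(s,t)$. For $i\geq1$, the network $N_i$ has nodes $s$, $s'$, and $t$, as well as nodes $v$ and $v_\ell$ for all $v\in V_1\cup V_2$ and $\ell\in\Sigma$. They are joined by the following \emph{elements}:
\begin{itemize}
\item a $1$-arc $(s,s')$;
\item $\nu_v$-arcs $(s',v)$ and $(v,v_\ell)$ for $v\in V_1$ and $\ell\in\Sigma$;
\item $\nu_w$-arcs $(w_\ell,w)$ and $(w,t)$ for $w\in V_2$ and $\ell\in\Sigma$;
\item a $(1/\abs E)$-copy of $N_{i-1}$ with source $v_\ell$ and sink $w_{\ell'}$, for each $e=(v,w)\in E$ and $(\ell,\ell')\in\Pi_e$.
\end{itemize}

\begin{lemma}\label{lem:gap}
Let $0\leq i\leq k$.
\begin{enumerate}[(a)]
\item If the formula is satisfiable, then $N_i$ has a unit flow whose cost and energy both equal $5i+1$.
\item Otherwise, every $s$--$t$ flow $f$ of value $\phi>0$ in $N_i$ satisfies $\Psi(f)\geq2^i\phi$.
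\end{enumerate}
\end{lemma}

\begin{proof}
Both statements hold for $i=0$, since $1+\phi^p\geq\phi$. Let $i\geq1$.

For~(a), take a labeling that satisfies all edges. For each edge, send $1/\abs E$ units from $s$ to $t$ through the copy selected by the labeling, using the scaled flow for $N_{i-1}$ inside the copy. The copies contribute $5(i-1)+1$ to the cost and to the energy. Every other $\theta$-arc that is used carries exactly $\theta$ units. So each of the five layers of such arcs contributes $1$.

For~(b), suppose that $\Psi\coloneqq\Psi(f)<2^i\phi$, and let $T=2^{k+3}$. The arc $(s,s')$ is used, so $\Psi\geq1$. Hence
\begin{equation}\label{eq:T}
1/T\leq\Psi/T<\phi/8.
\end{equation}
Regard every element as a single arc carrying its net flow, and decompose this flow conformally into simple $s$--$t$ paths and cycles. Without the copies, the network consists of two trees, one containing $s$ and one containing $t$. Every path therefore passes through an odd number of copies. Call a path \emph{direct} if it passes through only one. A direct path has the form $s,s',v,v_\ell,w_{\ell'},w,t$. We bound the flow on direct paths in three parts.

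First, call a $\theta$-arc or $\theta$-copy \emph{overloaded} if it carries $x$ units with $\abs x>T\theta$. A $\theta$-copy begins with a $\theta$-arc that carries all of its flow. So in both cases the element contributes at least $\theta\abs{x/\theta}^p\geq T\abs x$ to $\Psi$. The paths through overloaded elements thus carry at most $\Psi/T$ in total.

Second, let $\Sigma_v$ be the set of labels $\ell$ for which the arc between $v$ and $v_\ell$ is used. Call $v$ \emph{crowded} if $\abs{\Sigma_v}>T^2$. Since $\sum_v\nu_v\abs{\Sigma_v}\leq\Psi$, the values $\nu_v$ of the crowded nodes sum to at most $\Psi/T^2$. A direct path through $v$ uses the $\nu_v$-arc joining $v$ to $s'$ or to $t$. So the direct paths that meet a crowded node but no overloaded element carry at most $\Psi/T$.

Third, let $E'$ be the set of edges $e=(v,w)$ with uncrowded ends for which $\Pi_e$ meets $\Sigma_v\times\Sigma_w$. Choosing the label of each node $v$ with $\Sigma_v\neq\emptyset$ uniformly from $\Sigma_v$ satisfies each edge of $E'$ with probability at least $T^{-4}$. Since $2^{-40k}\leq T^{-10}$, we get $\abs{E'}\leq T^{-6}\abs E$. Every remaining direct path uses a copy that belongs to an edge of $E'$ and to one of the at most $T^4$ pairs in $\Sigma_v\times\Sigma_w$. This copy is not overloaded. These paths therefore carry at most $T^{-6}\abs E\cdot T^4\cdot T/\abs E=1/T$.

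By~\eqref{eq:T}, the direct paths carry less than $\phi/2$. All other paths pass through at least three copies, so the absolute net flows of the copies sum to at least $2\phi$. By induction and scaling, a copy with net flow $x$ in either direction contributes at least $2^{i-1}\abs x$ to $\Psi$. Hence $\Psi\geq2^i\phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of \Cref{thm:hard}]
Take $N_k$ with $B=5k+1$, and add a $2^k$-arc from $s$ to $t$ to ensure feasibility. This instance is constructed in time $n_0^{O(k^2)}$, and $\log m\leq Ck^2\log n_0$ for an absolute constant $C$. By \Cref{lem:gap}, $\mathrm{OPT}\leq5k+1$ if the formula is satisfiable. Otherwise, the cost and the effective resistance of any $y\leq\bar y$ sum to at least $2^k$.

Let $k$ be so large that $2^{k/2}(5k+1)<2^{k-1}$, and consider a relaxed $\varrho$-approximation with $\varrho\leq2^{k/2}$. Its output costs less than $2^{k-1}$ if the formula is satisfiable and more than $2^{k-1}$ otherwise. It thus decides satisfiability in time $n_0^{O(k^2)}$.

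For~(a), choose a constant $k$. For~(b), choose $k=\lceil(\log n_0)^{1/(2\varepsilon)}\rceil$. The running time is quasi-polynomial, and for large $n_0$,
\[
(\log m)^{1/2-\varepsilon}\leq k^{1-2\varepsilon}\sqrt{C\log n_0}\leq k/2.
\]
For~(c), choose $k=\lceil n_0^{\varepsilon/3}\rceil$. The running time is $2^{O(n_0^\varepsilon)}$. Since $x/\log x$ is increasing for large $x$, we have $\log m/\log\log m\leq3Ck^2/(2\varepsilon)$. So $\varepsilon'=\sqrt{\varepsilon/(6C)}$ suffices.
\end{proof}

The same instances answer the question of Chan et al.~\cite{Chan}.

\begin{corollary}\label{cor:chan}
Consider the problem of choosing arcs of given costs and resistances, within a budget, so as to minimize the effective resistance between $s$ and $t$. The lower bounds of \Cref{thm:hard} also hold for this problem. In particular, it has no constant-factor approximation unless $\mathsf P=\mathsf{NP}$, even for $r=1$.
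\end{corollary}

\begin{proof}
Take $N_k$ with budget $5k+1$. By \Cref{lem:gap}, the optimal resistance is at most $5k+1$ if the formula is satisfiable and at least $2^k-5k-1$ otherwise. Choose $k$ as above.
\end{proof}

\end{document}
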